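\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{protocol}{Protocol}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\dt}{\rightsquigarrow}
\allowdisplaybreaks

\begin{document}

\title{The Two-Party Secret Key Capacity Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two parties hold correlated data and talk in public in order to share a key that is hidden from an eavesdropper, who has correlated data of her own. Finding the largest possible key rate has been an open problem since Maurer, and Ahlswede and Csisz\'ar, posed it in 1993. We prove that this secret key capacity is uncomputable. No algorithm, given a finite memoryless source with rational probabilities, approximates it to within one bit, or to within any other additive constant. Hence the capacity has no single-letter formula, no effectively enumerable family of upper bounds is tight, and the blocklength needed to approach capacity has no computable bound. The same holds for protocols with two messages, whereas the capacity for one message has a classical single-letter formula. The proof rests on an operation called \emph{merging}, which draws a key from two pieces of correlation at once. We show that every nearly optimal protocol for our sources pairs up these pieces, and that the pairing is a system of permutations which nearly passes a prescribed test. The existence of such a system is undecidable, by the theorem that refuted the Aldous--Lyons conjecture.
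\end{abstract}

\section{Introduction}

A secret key (SK) agreement protocol lets two parties, who observe $X^n$ and $Y^n$, produce common random bits by public discussion. The bits must be concealed from an eavesdropper who hears the discussion and observes $Z^n$. For independent and identically distributed (IID) observations with distribution $P=P_{XYZ}$, the largest rate of such bits is the SK capacity $C(P)$, often written $S(X;Y\|Z)$. It was introduced in \cite{Mau93,AC93}. It is known when $X,Y,Z$ form a Markov chain in some order, and \cite{AC93} determined its analogue for protocols with a single message. When $Z$ is constant, much more is known, for any number of parties. Csisz\'ar and Narayan \cite{CN04} found the capacity by relating it to data exchange. Tyagi and Watanabe \cite{TW16} came within $O(n^{-1/2}\sqrt{\log n})$ of it with one protocol that serves all distributions.

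For a general $Z$, even the two-party capacity has remained unknown. Successively better bounds were given in \cite{MW99,RW03,GA10}; see \cite{AG25} for a recent account. The sources of positive capacity have a multi-letter description \cite{GGK20}, and sources that cost secret bits to create but yield none were recently found \cite{PGR26}.

One could try to evaluate $C(P)$ by searching through protocols of growing blocklength. This produces lower bounds, but no rule for when to stop. A single-letter formula would supply such a rule, which is a principal reason for wanting one \cite{Kor87}.

We show that there is no such rule. From a Turing machine $M$ and an integer $G$, we construct finitely many two-party sources $P_i$ and thresholds $\theta_i$ with the following property. If $M$ halts, then for some $i$ a two-message protocol extracts a perfect key from $P_i$ at rate at least $\theta_i+G$. If $M$ does not halt, then $C(P_i)\le\theta_i$ for all $i$, however many messages are allowed. Thus $C$ cannot be approximated to within any additive constant, and the border between computable and uncomputable lies between one message and two. We deduce that the channel model of \cite{Mau93,AC93} is uncomputable too, and that no convergence guarantee like that of \cite{TW16} is possible for general $Z$, even when $P$ is known.

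The hardness comes from a theorem of Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}. It says that one cannot tell whether some finite system of permutations passes a given local test everywhere, or every such system fails at a given fraction of its points. This is the only deep result that we use. The difficulty is that a test has many constraints, and with two parties we cannot assign a separate decoder to each. We assign to each constraint a family of \emph{ports}, which are correlations resembling oblivious transfer. A port has little mutual information compared with the size of its inputs. It can therefore impose a constraint on those inputs without showing them to the other party, and many ports can act on the same data.

Our sources have very large alphabets and large capacities. We do not address fixed small alphabets, or the decidability of the condition $C(P)>0$.

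Several other problems of information theory are known to be undecidable. They include the solvability of network coding instances and related questions on entropy vectors \cite{Li23,KY22,Yas25}. Those results concern exact feasibility and do not exclude approximation. Capacity cannot be approximated for channels with memory \cite{EP18}, but our sources have none. The result of \cite{BCLV,BCV} was applied in \cite{LTV25} to rule out effective bounds in graph theory. Among our tools, merging is modeled on Beaver's use of precomputed oblivious transfer \cite{Bea95}, and permutations are recovered with the linearity test of \cite{BLR93,BCHKS96}. A single-letter quantity similar to the loss term in Lemma~\ref{l:key} appears, for a different purpose, in \cite{AG25}.

Section~\ref{s:problem} defines the capacity and states the undecidability theorem for tests. Section~\ref{s:ideal} explains the reduction under two idealizations, and Section~\ref{s:full} gives the actual source and the main theorem. Consequences are drawn in Section~\ref{s:cons}. Proofs are collected in Section~\ref{s:proofs}.

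\emph{Notations.} All random variables are finite-valued, logarithms are to base $2$, and $\|\cdot\|$ is the variational distance. The symmetric difference of sets is denoted by $\sd$. Table~\ref{t:notation} lists the symbols used in the construction.

\begin{table}[h]
\centering
\begin{tabular}{ll}
\toprule
Notation & Description\\
\midrule
$\Gamma$, $\cW$, $\cA$ & Generators, words and accepted patterns of a test $\cT$\\
$\Omega_0$, $\Omega$, $\omega$ & Sites of one copy of the source, sites of $n$ copies, and $|\Omega|$\\
$\ell_u$ & Label of the site $u$\\
$\alpha^w(u)$, $\beta^w(u)$ & Values at $u$ of the streams, each of $D=|\cW|d$ bits\\
$\kappa$ & Number of checks\\
$N_0$, $N$ & Number of primary ports in one copy and in $n$ copies\\
$m$ & Length of a share of a port\\
$D_c$ & Length of party 2's addresses in check $c$\\
$S$, $L$ & The guarded variables, and their length in one copy\\
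$\eta$ & Accuracy parameter\\
\bottomrule
\end{tabular}
\caption{Symbols used in the construction.}
\label{t:notation}
\end{table}

\section{Secret key agreement and permutation tests}\label{s:problem}

Let $(X^n,Y^n,Z^n)$ be IID with distribution $P$. Party 1 observes $X^n$ and private coins $U_1$, and party 2 observes $Y^n$ and private coins $U_2$. Public coins $U$ are available to everyone. The coins are independent of each other and of the source. The parties take turns, for finitely many rounds, in sending messages that depend on what the sender has seen so far. After the transcript $\Pi$ is complete, party $i$ outputs $K_i\in\cK$.

\begin{definition}
The outputs form an \emph{$(\epsilon,\delta)$-SK} of length $\log|\cK|$ if
\[
\Pr(K_1\ne K_2)\le\epsilon,\qquad
\big\|P_{K_1\Pi UZ^n}-P_{\rm unif}\times P_{\Pi UZ^n}\big\|\le\delta .
\]
The key is \emph{perfect} if $\epsilon=\delta=0$. A rate $\rho$ is achievable if, for all $\epsilon,\delta>0$ and all large $n$, there is an $(\epsilon,\delta)$-SK of length at least $n\rho$. The \emph{SK capacity} $C(P)$ is the supremum of achievable rates. We write $C_2(P)$ for the supremum when the discussion consists of one message from party 1 and one reply.
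\end{definition}

Clearly $C_2\le C$. When a source is the input or output of an algorithm, it is given as a table of rational probabilities.

We next describe the problem from which we reduce. Let $\Gamma$ be a finite nonempty set. An \emph{action} $\sigma$ on a finite nonempty set assigns a permutation $\sigma_g$ of that set to each $g\in\Gamma$. It extends to the free group on $\Gamma$ by $\sigma_{ww'}=\sigma_w\sigma_{w'}$. The identity of the free group is denoted by $e$.

\begin{definition}
A \emph{test} is a triple $\cT=(\Gamma,\cW,\cA)$. Here $\cW$ is the set of all elements of the free group up to some positive word length, and $\cA$ is a family of subsets of $\cW$. A point $u$ of an action $\sigma$ is \emph{accepted} if $\{w\in\cW:\sigma_wu=u\}\in\cA$, and is \emph{rejected} otherwise.
\end{definition}

\begin{theorem}[\cite{BCLV,BCV}]\label{t:bclv}
There is an algorithm that maps a Turing machine $M$ to a test $\cT$ and a rational $\gamma>0$ such that the following hold. If $M$ halts, some action has all its points accepted. If $M$ does not halt, every action has at least a fraction $\gamma$ of its points rejected.
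\end{theorem}

This combines Theorems 7.3 and 7.4 of \cite{BCLV}, the second of which is proved in \cite{BCV}; see also the summary in \cite[Section 2]{LTV25}. There, a test applies one of finitely many challenges at random. We accept a point when it passes all challenges of positive probability. This preserves perfect actions and cannot lower the probability of rejection.

\section{The reduction under ideal assumptions}\label{s:ideal}

This section introduces the building block of the source and explains its purpose. The definition of a port, Protocol~\ref{p:merge} and identity \eqref{e:merge} are used later. The rest is motivation.

A \emph{port} gives party 1 a triple $(x,p,r)$ and party 2 a triple $(j,q,s)$ satisfying
\begin{equation}\label{e:port}
r+s=p(j)+q(x)\qquad\text{in }\F_2^m .
\end{equation}
The \emph{addresses} $x$ and $j$ are long binary strings. The \emph{table} $p$ is a uniformly random affine map from party 2's address space to $\F_2^m$. The table $q$ is a uniformly random map, not restricted to be affine, from party 1's address space to $\F_2^m$. The \emph{share} $r$ is uniform, and \eqref{e:port} defines the share $s$. Thus each party holds the table that is read at the other's address.

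A port carries $m$ bits of mutual information. They become common randomness if either party announces its address and table. We shall forbid this by declaring certain variables \emph{guarded}. In a \emph{primary} port $p$ and $j$ are guarded. In a \emph{secondary} port, whose variables we mark with primes, $q'$ is guarded. Parts of $x$ and $x'$ are guarded as well. Some key can still be obtained from a primary and a secondary port together.

\begin{protocol}[Merging a primary port with a secondary port]\label{p:merge}
The two ports have the same address spaces, and $\bar x=x+x'$ is made public no later than Step 1.
\begin{enumerate}
\item Party 1 sends $\bar p=p+p'$.
\item Party 2 sends $\bar j=j+j'$ and the table $\bar q(\cdot)=q(\cdot)+q'(\cdot+\bar x)$.
\item Party 1 outputs the left side, and party 2 the right side, of
\begin{equation}\label{e:merge}
r+r'+\bar q(x)+p'(\bar j)+p'(0)=s+s'+\bar p(j).
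\end{equation}
\end{enumerate}
\end{protocol}

To verify \eqref{e:merge}, add the two instances of \eqref{e:port} and use $p'(j')=p'(j)+p'(\bar j)+p'(0)$.

\begin{example}
Let $x$ and $x'$ be independent and uniform, and guard the first half of $x$ and the second half of $x'$. In each of $\bar x,\bar p,\bar j,\bar q$, every guarded bit is masked by an unguarded one. So the transcript and the $m$-bit output are jointly independent of the guarded variables.
\end{example}

Now make two idealizations.
\begin{enumerate}
\item[(a)] \emph{Perfect guard:} the transcript and the key must be jointly independent of the guarded variables.
\item[(b)] \emph{Merging only:} ports are grouped into families, called checks, and key is obtained only by merging two ports of one check.
\end{enumerate}
Let the observations be spread over a set of \emph{sites}, with one primary and one secondary port of each check at every site. A protocol that wastes no port then chooses one permutation of the sites for each check. We tie these permutations together by letting different checks read party 1's addresses from the same data.

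\begin{example}
Give party 1 strings $\alpha^w(u)$ and $\beta^w(u)$ at each site $u$, each with a guarded block. Consider a check with primary address $\beta^g$ and secondary address $\beta^e$. Merging it along a permutation $\tau_g$ publishes $\beta^g(u)+\beta^e(\tau_gu)$. Consider next a check with primary address $(\alpha^{wg},\beta^g)$ and secondary address $(\alpha^w,\beta^e)$. It must use the same permutation. Otherwise the sum of $\beta^e$ at two distinct sites would be public, against (a). Hence $\alpha^{wg}(u)+\alpha^w(\tau_gu)$ is public, and by induction so is $\alpha^w(u)+\alpha^e(\tau_wu)$. If the source makes $\alpha^w(u)$ equal to $\alpha^e(u)$, then (a) forces $\tau_wu=u$. So the source can impose relations on permutations of a set whose size, the blocklength, it does not know.
\end{example}

Neither assumption holds as stated. In place of (a), we give the parties a long common string whose secrecy decreases when the guarded variables are exposed (Lemma~\ref{l:key}). In place of (b), we prove that an arbitrary protocol of nearly optimal rate creates the same dependences among party 1's addresses as merging does (Lemmas~\ref{l:check} and~\ref{l:perm}).

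\section{The reduction: Full description}\label{s:full}

Fix a test $\cT=(\Gamma,\cW,\cA)$.

\emph{Labels and sites.} A test may also require that a word does not fix a point. We certify this by colors. A \emph{label} is a map $\ell:\cW\to\{1,\dots,|\cW|\}$ such that
\[
\Fix(\ell):=\{w:\ell(w)=\ell(e)\}\in\cA .
\]
One should think of $\ell(w)$ as the color of the point reached by $w$. A \emph{link} is a pair $(w,g)$ with $g\in\Gamma$ and $w,wg\in\cW$. A distribution $\nu$ on labels is \emph{balanced} if
\[
\nu\{\ell:\ell(wg)=\chi\}=\nu\{\ell:\ell(w)=\chi\}
\]
for every link $(w,g)$ and every color $\chi$. We define a source $P_\nu$ for each rational balanced $\nu$. Take a finite set $\Omega_0$ of sites, with fixed labels $\ell_u$ whose empirical distribution is $\nu$. For $n$ copies of the source, the set of sites is $\Omega=\Omega_0\times\{1,\dots,n\}$, and $\omega=|\Omega|$.

\emph{Checks.} Party 1 will hold \emph{streams} $\alpha^w$ and $\beta^w$, $w\in\cW$, each of which has a value at every site. A \emph{check} specifies a set $E$ of sites that carry a primary port and a set $E'$ of sites that carry a secondary port. It also specifies which streams are party 1's addresses in these ports. The checks are listed in Table~\ref{t:checks}. Since $\nu$ is balanced, $|E|=|E'|$ in each of them. Number the checks $1,\dots,\kappa$, and note that $\kappa$ depends only on $\cT$.

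\begin{table}[h]
\centering
\begin{tabular}{clllll}
\toprule
Type & One check for each & $x$ & $x'$ & $E$ & $E'$\\
\midrule
1 & ordered pair $w\ne w'$ in $\cW$ & $\alpha^w$ & $\alpha^{w'}$ & all sites & all sites\\
1 & ordered pair $w\ne w'$ in $\cW$ & $\beta^w$ & $\beta^{w'}$ & all sites & all sites\\
2 & link $(w,g)$ & $(\alpha^{wg},\beta^g)$ & $(\alpha^w,\beta^e)$ & all sites & all sites\\
3 & link $(w,g)$ and color $\chi$ & $\beta^g$ & $\beta^e$ & $\{u:\ell_u(wg)=\chi\}$ & $\{u:\ell_u(w)=\chi\}$\\
\bottomrule
\end{tabular}
\caption{The checks.}
\label{t:checks}
\end{table}

\emph{Parameters.} Let $G\ge1$ and $1/\eta\ge2$ be integers, and put $m=G/\eta$. For a positive multiple $d$ of $m/\eta$, put
\[
D=|\cW|d,\qquad D_c=d/\eta^{c}\quad(0\le c\le\kappa).
\]
Take the least such $d$ for which the last of the following inequalities holds; the first two are automatic:
\begin{equation}\label{e:par}
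1\le\eta m,\qquad m\le\eta d,\qquad D_\kappa\le\eta\,2^{\eta d-2m}.
\end{equation}

\emph{Streams and ports.} The values $\alpha^w(u),\beta^w(u)\in\F_2^D$ are independent and uniform, except that
\begin{equation}\label{e:tie}
\alpha^w(u)=\alpha^e(u)\qquad\text{for }w\in\Fix(\ell_u).
\end{equation}
In a port of check $c$ at site $u$, party 1's address is the value at $u$ of the stream or pair of streams in Table~\ref{t:checks}. Party 2's address is uniform on $\F_2^{D_c}$. The variables $p,q,j,r$ of all ports are mutually independent and independent of the streams.

Let $A$ consist of the streams and party 1's triples, and let $B$ consist of party 2's triples. Let $N_0\le\kappa|\Omega_0|$ be the number of primary ports, which is also the number of secondary ports. The shares $s$ are uniform and independent of party 2's addresses and tables, and those are independent of $A$. Therefore
\begin{equation}\label{e:IAB}
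I(A;B)=2mN_0 .
\end{equation}

\emph{The guard.} Split each string in $\F_2^D$ into blocks of $d$ bits, indexed by $\cW$. The guarded variables are:
\begin{itemize}
\item block $w$ of $\alpha^w(u)$ and block $w$ of $\beta^w(u)$, for all $w$ and $u$;
\item $p$ and $j$ in every primary port;
\item $q'$ in every secondary port.
\end{itemize}
They are independent and uniform, also under \eqref{e:tie}. Let $S$ be their concatenation and $L$ its length, and regard $S$ as an element of the field $\F_{2^L}$. Let $R$ be uniform on this field and $\lambda$ uniform on its nonzero elements, independently of each other and of $(A,B)$. The source $P_\nu$ is
\begin{equation}\label{e:source}
X=(A,R),\qquad Y=(B,R),\qquad Z=(\lambda,\,R+\lambda S).
\end{equation}
Its threshold is the integer
\[
\theta_\nu=L+mN_0-(\kappa+1)\eta m|\Omega_0| .
\]
It is positive, because every site has a guarded table of $m2^D$ bits and $2^D\ge D_\kappa\ge\kappa+1$.

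The next two theorems compare the key rate of $P_\nu$ with $\theta_\nu$.

\begin{theorem}\label{t:complete}
Suppose that some action has all its points accepted by $\cT$. Then there is a balanced distribution $\mu$ such that
\[
C_2(P_\nu)\ge\theta_\nu+G
\]
for every rational balanced $\nu$ with $\nu\ge(1-\eta)\mu$ coordinatewise. This rate is attained by a perfect SK at a finite blocklength.
\end{theorem}

\begin{theorem}\label{t:sound}
There is a constant $c_\cT$, which depends only on $\cT$ and is computable from it, with the following property. Suppose that some protocol obtains from $n$ copies of $P_\nu$ an $(\epsilon,\delta)$-SK of length $k$, where
\[
(1-\epsilon-\delta)k\ge n\theta_\nu .
\]
Then some action on $n|\Omega_0|$ points has at most a fraction $c_\cT\eta$ of its points rejected.
\end{theorem}

The distribution $\mu$ in Theorem~\ref{t:complete} is not known in advance, but finitely many choices of $\nu$ cover all possibilities. This leads to our main result.

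\begin{theorem}\label{t:main}
There is an algorithm that maps a Turing machine $M$ and an integer $G\ge1$ to a finite list of two-party sources $P_i$ and positive integers $\theta_i$ such that:
\begin{enumerate}
\item if $M$ halts, then $C_2(P_i)\ge\theta_i+G$ for some $i$;
\item if $M$ does not halt, then $C(P_i)\le\theta_i$ for every $i$.
\end{enumerate}
\end{theorem}

\section{Formulas, blocklengths and channels}\label{s:cons}

Call a real function $\Psi$ of sources \emph{computable from above} if some algorithm, given $P$ and a rational $\theta$, halts exactly when $\Psi(P)<\theta$.

\begin{corollary}\label{c:formula}
Let $b\ge0$ be any constant. No function $\Psi$ that is computable from above satisfies
\[
C_2(P)-b\le\Psi(P)\le C(P)+b\qquad\text{for all }P .
\]
In particular, no algorithm approximates $C$, or $C_2$, to within $b$ bits.
\end{corollary}

By a single-letter formula we mean finitely many maximizations and minimizations of a rational linear combination of entropies, over auxiliary channels whose alphabet sizes are computable from those of the source. Any such formula can be evaluated to any accuracy by a grid search. So none equals $C$ or $C_2$. The conclusion persists if we add an outer infimum over auxiliary variables of unbounded size, or over an effectively enumerable family of formulas, since the result is still computable from above. The upper bounds of \cite{MW99,RW03,GA10} are of this kind. Every upper bound of this kind exceeds $C$ by arbitrarily large amounts.

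Without side information at the eavesdropper, \cite{TW16} gives an explicit speed at which the key rate approaches capacity. In general there is no effective speed at all.

\begin{corollary}\label{c:block}
No algorithm, given $P$ and a rational $\epsilon>0$, outputs an $n\ge1$ such that $n$ copies of $P$ yield an $(\epsilon,\epsilon)$-SK of length at least $n(C(P)-1)$.
\end{corollary}

The papers \cite{Mau93,AC93} also pose a \emph{channel model}. There party 1 chooses the inputs of a memoryless channel with one output for party 2 and one for the eavesdropper. Public discussion is allowed between channel uses.

\begin{corollary}\label{c:channel}
No algorithm approximates, to within a fixed additive constant, the SK capacity of a given finite channel with rational transition probabilities.
\end{corollary}

\section{Technical results and proofs}\label{s:proofs}

In Sections~\ref{s:pc}--\ref{s:ps} we work with $n$ copies of $P_\nu$. The symbols $A,B,R,S,\lambda,Z$ and the sets $E,E'$ refer to all copies together, and $N=nN_0\le\kappa\omega$.

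Every constant hidden in $O(\cdot)$ depends only on $\cT$. In particular it does not depend on $\nu,n,\eta,G$, the protocol, or any set of sites under discussion. Each constant is obtained from $|\cW|$, $\kappa$ and absolute constants by the arithmetic shown in the proofs, so it is computable from $\cT$. Note that $D=O(d)$.

\subsection{Proof of Theorem~\ref{t:complete}}\label{s:pc}

Let $\sigma$ be an action on $\Omega^*$ with all points accepted. Join $u$ to $\sigma_wu$ whenever $w\in\cW$ and $\sigma_wu\ne u$. Since $\cW$ is closed under inverses, this graph has degrees less than $|\cW|$, so it has a proper coloring with $|\cW|$ colors. Let $\ell_u(w)$ be the color of $\sigma_wu$. Then
\begin{equation}\label{e:honest}
\Fix(\ell_u)=\{w:\sigma_wu=u\}\in\cA,\qquad
\ell_u(wg)=\ell_{\sigma_gu}(w)\ \text{ for every link }(w,g).
\end{equation}
So each $\ell_u$ is a label, and the empirical distribution $\mu$ of these labels is balanced.

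Let $\nu\ge(1-\eta)\mu$ and $n=|\Omega^*|/\eta$. The union of $(1/\eta-1)|\Omega_0|$ disjoint copies of $\Omega^*$ has $(1-\eta)\omega\mu(\ell)\le\omega\nu(\ell)$ points with label $\ell$. We may therefore identify it, preserving labels, with a set of \emph{used} sites in $\Omega$. The action $\sigma$ then acts on the used sites, and $\eta\omega$ sites are left over.

\begin{protocol}[SK agreement from an action]\label{p:main}
In a check of type 1, pair the primary port at each used site $u$ with the secondary port at $\sigma_{w'}^{-1}\sigma_wu$. In a check of type 2 or 3, pair it with the secondary port at $\sigma_gu$.
\begin{enumerate}
\item Party 1 sends $\alpha^w(u)+\alpha^e(\sigma_wu)$ and $\beta^w(u)+\beta^e(\sigma_wu)$ for all $w\in\cW$ and all used $u$. It also sends $\bar p$ for every pair of ports.
\item Party 2 sends $\bar j$ and $\bar q$ for every pair.
\item The key consists of $R$ and the values \eqref{e:merge} of all pairs.
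\end{enumerate}
\end{protocol}

By \eqref{e:honest}, the pairing is a bijection between the used sites of $E$ and those of $E'$ in every check. For each pair, $\bar x$ is a sum of strings sent in Step 1. Thus Protocol~\ref{p:merge} can be carried out, and the two keys agree.

We turn to secrecy. The sum $\alpha^w(u)+\alpha^e(\sigma_wu)$ vanishes if $w\in\Fix(\ell_u)$, by \eqref{e:tie} and \eqref{e:honest}. Otherwise it contains its own independent uniform term $\alpha^w(u)$. So $\alpha^e$ remains uniform given all these sums. Given the sums, the guarded block of $\alpha^w(u)$ is a known translate of block $w$ of $\alpha^e(\sigma_wu)$. As $w$ and the used site $u$ vary, each block of $\alpha^e$ on the used sites occurs exactly once. The same argument applies to $\beta$. Hence the guarded blocks are independent of the sums.

Now fix all streams. For each pair of ports, with $K'$ denoting the value \eqref{e:merge}, the map
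\[
(p,p',j,j',q,q',r,r')\mapsto(p,\bar p,j,\bar j,\bar q,q',r,K')
\]
is a bijection. Its output is therefore uniform. Nothing at an unused site is touched. It follows that $S$ and the values $K'$ of all pairs are jointly uniform and independent of $(\Pi,R,\lambda)$. So $R+\lambda S$ is uniform given the key, $\Pi$ and $\lambda$, and the key is uniform and independent of $(\Pi,Z)$.

At least $N-\kappa\eta\omega$ pairs are merged. The rate is thus at least
\[
L+mN_0-\kappa\eta m|\Omega_0|=\theta_\nu+G|\Omega_0| .
\]
Running the protocol in parallel on many blocks completes the proof. \qed

\subsection{Properties of the guard and of a port}

The first lemma shows that a protocol pays both for exposing $S$ and for leaving correlation unused.

\begin{lemma}\label{l:key}
For every $(\epsilon,\delta)$-SK of length $k$ obtained from $n$ copies of $P_\nu$, there is a random variable $V$, jointly distributed with $(A,B)$, such that
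\[
(1-\epsilon-\delta)k\le nL+2mN-\big[I(A;B|V)+I(S;V)\big]+n\log3+2 .
\]
\end{lemma}

\begin{proof}
Put $F=(\Pi,U)$, $K=K_1$ and $V=(F,R,K)$. We first show that
\begin{equation}\label{e:guard}
H(Z|F)\ge H(\lambda)+H(R|F)-n\log3 .
\end{equation}
Let $(R_0,S_0)$ have any distribution on $\F_{2^L}^2$, and let $\lambda_0$ be an independent uniform nonzero element. Two distinct points $(r,s)$ give the same value of $r+\lambda_0s$ for at most one $\lambda_0$. Jensen's inequality, applied to the average over $\lambda_0$, gives
\[
H(R_0+\lambda_0S_0\,|\,\lambda_0)\ge-\E\log\Big(P_{R_0}(R_0)+\frac1{2^L-1}\Big)\ge H(R_0)-\log3 .
\]
The last step holds because the numbers $P_{R_0}(r)+1/(2^L-1)$ sum to at most $3$. Next, let $W_t=(F,R_1,\dots,R_{t-1},Z_{t+1},\dots,Z_n)$. Telescoping, as in \cite{CK78}, gives
\[
H(Z|F)-H(R|F)=\sum_{t=1}^n\big[H(Z_t|W_t)-H(R_t|W_t)\big].
\]
Since $\lambda_t$ is independent of $(W_t,R_t,S_t)$, the one-letter bound applies for each value of $W_t$. This proves \eqref{e:guard}.

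The pair $(R,Z)$ is in bijection with $(R,S,\lambda)$, and $\lambda$ is independent of $(K,R,S,F)$. Hence
\begin{align}
H(K|F,Z)&\le H(\lambda)+H(K,R,S|F)-H(Z|F)\notag\\
&\le H(K|F,R)+H(S|V)+n\log3 .\label{e:k1}
\end{align}
Let $A^*=(A,U_1)$ and $B^*=(B,U_2)$. Conditioning on a message that one party computes does not increase the conditional mutual information between the parties. Induction over the messages and \eqref{e:IAB} give $I(A^*;B^*|F,R)\le2mN$. As $K$ is a function of $(A^*,F,R)$, Fano's inequality yields
\begin{align}
H(K|F,R)-\epsilon k-1&\le I(K;B^*|F,R)=I(A^*;B^*|F,R)-I(A^*;B^*|V)\notag\\
&\le2mN-I(A;B|V).\label{e:k2}
\end{align}
Finally, by secrecy $K$ can be coupled to agree, with probability at least $1-\delta$, with a uniform variable independent of $(F,Z)$. So $H(K|F,Z)\ge(1-\delta)k-1$, again by Fano's inequality. Combine this with \eqref{e:k1}, \eqref{e:k2} and $H(S|V)=nL-I(S;V)$.
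\end{proof}

The second lemma says that a port keeps nearly all of its $m$ bits under any conditioning that leaves one table nearly uniform and the address into that table hard to guess. Given a random variable $\Theta$ and a level $h$, we call an address $j$ \emph{predictable} on the event $P_{j|\Theta}(j|\Theta)>2^{-h}$. For each value of $\Theta$, at most $2^h$ addresses are predictable.

\begin{lemma}\label{l:port}
Let $\Theta,\zeta,B_0$ be random variables, and let $p$ be a random member of a family $\cH$ of maps into $\F_2^m$. Suppose that $j$ is a function of $B_0$, and that $p(j)=\varphi(\zeta,B_0)$ for a fixed function $\varphi$. Put $\Delta=\log|\cH|-H(p|\zeta,\Theta)$ and let $h>m$. Then
\[
I(p,\zeta;B_0|\Theta)\ge m\Big(1-\Pr(j\text{ is predictable})-\frac{\Delta+1}{t}\Big)-2,
\]
where $t=h-m$ if $\cH$ consists of all affine maps, and $t=2^{h-2m}$ if $\cH$ consists of all maps.
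\end{lemma}

\begin{proof}
Fix values $\vartheta$ of $\Theta$ and $z$ of $\zeta$. Draw $B_0$ from its distribution given only $\Theta=\vartheta$. Let $\pi(i,v)$ be the probability that $j=i$, that $j$ is not predictable, and that $\varphi(z,B_0)=v$. The numbers $\pi_i=\sum_v\pi(i,v)$ are at most $2^{-h}$ and sum to at most $1$. Call $p_0\in\cH$ \emph{bad} for $(\vartheta,z)$ if
\[
\sum_i\pi(i,p_0(i))>2^{1-m}.
\]

Let $p_0$ be uniform on $\cH$. The $i$th term lies in $[0,\pi_i]$, and the sum has mean at most $2^{-m}$. For affine maps the terms are pairwise independent, so the variance is at most $2^{-h-m}$. By Chebyshev's inequality, $p_0$ is bad with probability at most $2^{m-h}$. For arbitrary maps the terms are independent and $\sum_i\pi_i^2\le2^{-h}$. By Hoeffding's inequality, the probability is at most $\exp(-2^{h-2m+1})$. In both cases it is at most $2^{-t}$.

For distributions $P',Q'$ and an event $\mathcal E$, data processing gives
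\begin{equation}\label{e:dpi}
\mathrm{KL}(P'\|Q')\ge P'(\mathcal E)\log\frac1{Q'(\mathcal E)}-1 .
\end{equation}
Now $\Delta$ is the divergence of the law of $(p,\zeta,\Theta)$ from the law in which $p$ is uniform and independent of $(\zeta,\Theta)$. By \eqref{e:dpi}, $p$ is bad for $(\Theta,\zeta)$ with probability at most $(\Delta+1)/t$.

Let $\mathcal E$ be the event that $p$ is not bad, $j$ is not predictable, and $p(j)=\varphi(\zeta,B_0)$. Its true probability is at least $1-\Pr(j\text{ is predictable})-(\Delta+1)/t$. Under $P_\Theta P_{p\zeta|\Theta}P_{B_0|\Theta}$ its probability is at most $2^{1-m}$. So \eqref{e:dpi} gives $I(p,\zeta;B_0|\Theta)\ge(m-1)\Pr(\mathcal E)-1\ge m\Pr(\mathcal E)-2$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:sound}}\label{s:ps}

By the hypothesis, Lemma~\ref{l:key} and \eqref{e:par}, there is a $V$ with
\begin{equation}\label{e:hyp}
I(A;B|V)+I(S;V)\le mN+(\kappa+5)\eta m\omega .
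\end{equation}
We use nothing else about the protocol. Both terms on the left are $O(m\omega)$.

Let $S_1$ and $S_2$ be disjoint collections of guarded variables, and let $\xi$ be any random binary string. Write $\mathrm{len}$ for length in bits. Since $I(S_1;V,S_2)\le I(S;V)$,
\begin{equation}\label{e:f1}
H(S_1|V,S_2,\xi)\ge\mathrm{len}(S_1)-\mathrm{len}(\xi)-O(m\omega).
\end{equation}
If party 2 holds both $S_1$ and $S_2$, then $I(S_1;A|V,S_2)\le I(A;B|V)$, and so
\begin{equation}\label{e:f2}
H(S_1|V,S_2,A,\xi)\ge\mathrm{len}(S_1)-\mathrm{len}(\xi)-O(m\omega).
\end{equation}
The same holds with $B$ in place of $A$ if party 1 holds both collections.

Let $V'$ consist of $V$ and the tables $p$ of all primary ports. For a stream or a pair of streams $a$, and a possibly random set $T\subseteq\Omega$, let $a_T$ denote $T$ together with the values $(a(u))_{u\in T}$. We write
\[
\xi\dt\xi'\qquad\text{if}\qquad H(\xi'|\xi,V')=O(\eta d\omega),
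\]
and say that $\xi$ \emph{determines} $\xi'$. This relation may be chained, and its conclusions combined, a number of times that depends only on $\cT$. A random subset of $\Omega$ has entropy at most $\omega\le\eta d\omega$, so it is determined by anything.

The following lemma is the main step. In each check, any set of primary addresses determines nearly as many secondary addresses.

\begin{lemma}\label{l:check}
Consider any check $c$, with data $x,x',E,E'$, and any fixed $T\subseteq E$. There is a set $T'\subseteq E'$, which is a function of $(A,B,V)$, such that
\[
x_T\dt x'_{T'}\qquad\text{and}\qquad\E|T'|\ge|T|-O(\eta\omega).
\]
\end{lemma}

\begin{proof}
List the following $N+|T|$ ports, in this order:
\begin{enumerate}
\item[(a)] the secondary ports of checks $1,\dots,c-1$;
\item[(b)] the primary ports of check $c$ at the sites of $T$;
\item[(c)] the secondary ports of check $c$;
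\item[(d)] the primary ports of checks $c+1,\dots,\kappa$, one check after another.
\end{enumerate}
Let $A_i$ and $B_i$ be the triples of the two parties in the $i$th port. We expose the ports one at a time, revealing $A_i$ if the port is primary and $B_i$ if it is secondary. In both cases the revealed table is guarded. Let $\Theta_i$ consist of $V$ and everything revealed before port $i$. For a primary port,
\[
I(A;B|\Theta_i)=I(A_i;B|\Theta_i)+I(A;B|\Theta_{i+1}),
\]
and the symmetric identity holds for a secondary port. Therefore
\begin{equation}\label{e:chain}
I(A;B|V)\ge\sum_iI(A_i;B_i|\Theta_i).
\end{equation}
We bound each term by Lemma~\ref{l:port}, with $\Theta=\Theta_i$, and write $\Delta_i$ for the corresponding $\Delta$.

\emph{Primary ports.} Consider the listed primary ports of one check $c'\ge c$. Apply the lemma to the table $p$ and the address $j$, with $\zeta=(x,r)$, $B_0=B_i$ and $h=D_{c'}/2$. Then $t\ge D_{c'}/4$. Let $\xi$ consist of all streams, all shares, and party 2's addresses in the checks numbered below $c'$. Its length is
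\[
O(D_{c'-1}\omega)=O(\eta D_{c'}\omega).
\]
Every secondary port exposed so far belongs to a check numbered below $c'$. So $(\zeta,\Theta_i)$ is a function of $V$, $\xi$ and the guarded tables revealed before port $i$. The chain rule and \eqref{e:f1} give $\sum_i\Delta_i=O(\eta D_{c'}\omega)$. Hence $\sum_i(\Delta_i+1)/t=O(\eta\omega)$.

Let $S_1$ be the collection of party 2's addresses in these ports, and let $\cP$ be the random set of ports at which this address is predictable. Let $S_2$ be the collection of tables $q'$ of all secondary ports. Each $\Theta_i$ under consideration is a function of $(V,S_2,A,\xi)$. Given these variables, $S_1$ can be described by $\cP$, by one of at most $2^h$ choices for each port in $\cP$, and by $D_{c'}$ bits for each other port. So
\[
H(S_1|V,S_2,A,\xi)\le\omega+\mathrm{len}(S_1)-\tfrac12D_{c'}\E|\cP| .
\]
Comparison with \eqref{e:f2} gives $\E|\cP|=O(\eta\omega)$.

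\emph{Secondary ports.} Apply the lemma to the table $q'$ and the address $x'$, with $\zeta=(j',s')$, $B_0=A_i$ and $h=\eta d$. By \eqref{e:par}, $h>m$ and $t=2^{\eta d-2m}\ge D_\kappa/\eta$. This time let $\xi$ consist of all streams, shares and addresses, which have length $O(D_\kappa\omega)$. Again $(\zeta,\Theta_i)$ is a function of $V$, $\xi$ and the guarded tables revealed earlier. Applying the chain rule and \eqref{e:f1} to each of (a) and (c) gives $\sum_i\Delta_i=O(D_\kappa\omega)$. Hence $\sum_i(\Delta_i+1)/t=O(\eta\omega)$.

Consider one check in (a), and let $\cP$ be the set of its secondary ports with a predictable address. Here every $\Theta_i$ is a function of $(V,B)$. Let $S_1$ contain, for each of these secondary ports, the guarded block of the first stream in its address. These blocks lie at distinct sites. For a port in $\cP$, the block has at most $2^{\eta d}$ possible values. As above,
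\[
H(S_1|V,B)\le\omega+\mathrm{len}(S_1)-(1-\eta)d\,\E|\cP| .
\]
The version of \eqref{e:f2} for party 1 gives $\E|\cP|=O(m\omega/d)=O(\eta\omega)$.

\emph{Conclusion.} Define $T'$ to be the set of sites at which the port in (c) has a predictable address. The terms $-2$ from Lemma~\ref{l:port} add up to $O(\omega)=O(\eta m\omega)$ in absolute value. So \eqref{e:chain} gives
\[
I(A;B|V)\ge m\big(N+|T|-\E|T'|\big)-O(\eta m\omega).
\]
With \eqref{e:hyp}, this proves the bound on $\E|T'|$.

Let $r_T$ denote party 1's shares in (b). In (c), each $\Theta_i$ is a function of $(x_T,V',r_T,B)$. By the definition of $T'$,
\[
H(x'_{T'}\,|\,T',x_T,V',r_T,B)\le\eta d\omega .
\]
Removing $(r_T,B)$ from the conditioning increases this entropy by at most
\[
H(r_T)+I(A;B|T',x_T,V',r_T)\le m\omega+H(T')+I(A;B|V)=O(m\omega).
\]
Here we used that $x_T$, $r_T$ and the primary tables $p$ are functions of $A$. Since $m\le\eta d$ and $H(T')\le\omega$, we obtain $x_T\dt x'_{T'}$.
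\end{proof}

The ports play no further role. We next show that each stream is nearly uniform given $V'$, so that entropy counts sites.

\begin{lemma}\label{l:count}
Let $T,T',T''$ be arbitrary random subsets of $\Omega$, and let $a,b$ be streams.
\begin{enumerate}
\item[(i)] For all $w,w'\in\cW$, \ $H(\alpha^w_T,\beta^{w'}_{T'}|V')=D(\E|T|+\E|T'|)\pm O(\eta d\omega)$.
\item[(ii)] If $a_T\dt b_{T'}$, then $\E|T'|\le\E|T|+O(\eta\omega)$.
\item[(iii)] Suppose that $a_T\dt b_{T'}$ and $\E|T'|\ge\E|T|-O(\eta\omega)$. Then $b_{T'}\dt a_T$, and $a_T\dt b_{T''}$ implies $\E|T''\setminus T'|=O(\eta\omega)$.
\item[(iv)] If $a_T\dt a_{T''}$, then $\E|T''\setminus T|=O(\eta\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:check} to the checks of type 1, with the set $\Omega$. The resulting sets miss $O(\eta\omega)$ sites on average, and the values there cost $O(\eta D\omega)$ bits. So $(\alpha^w_\Omega,\beta^{w'}_\Omega)$ determines all streams. In particular it determines all guarded blocks, whose total length is $2|\cW|d\omega=2D\omega$. By \eqref{e:f1},
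\[
H(\alpha^w_\Omega,\beta^{w'}_\Omega|V')\ge2D\omega-O(\eta d\omega).
\]
The entropy in (i) is at most $2\omega+D(\E|T|+\E|T'|)$. The same upper bound for the complementary sets, subadditivity and the last display give the lower bound in (i).

Taking one set empty in (i) shows that $H(a_T|V')=D\E|T|\pm O(\eta d\omega)$, and (ii) follows. The first claim of (iii) follows from
\[
H(a_T|b_{T'},V')=H(b_{T'}|a_T,V')+H(a_T|V')-H(b_{T'}|V').
\]
For the second, apply (ii) to $a_T\dt b_{T'\cup T''}$. Part (iv) is the case $b=a$, $T'=T$.
\end{proof}

Write $T\approx T'$ if $\E|T\sd T'|=O(\eta\omega)$. In that case $a_T\dt a_{T'}$ for every stream $a$. Call a random set \emph{fresh} if it is uniform over all subsets of $\Omega$ and independent of $(A,B,V)$. Our estimates are uniform over fixed sets. By averaging, they also hold for random sets independent of $(A,B,V)$. A fresh set stays fresh if we apply to it a permutation of $\Omega$ that is a function of $(A,B,V)$, or take its symmetric difference with a set that is such a function.

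\begin{lemma}\label{l:perm}
For each $g\in\Gamma$ there is a permutation $\tau_g$ of $\Omega$, which is a function of $(A,B,V)$, such that $\beta^g_T\dt\beta^e_{\tau_gT}$ for every fixed $T\subseteq\Omega$.
\end{lemma}

\begin{proof}
Put $a=\beta^g$ and $b=\beta^e$. Let $f(T)$ be the set that Lemma~\ref{l:check} assigns to $T$ in the type 1 check from $a$ to $b$. By Lemma~\ref{l:count}(ii), $\E|f(T)|=|T|\pm O(\eta\omega)$.

\emph{The map $f$ is nearly additive.} Let $T_1,T_2$ be disjoint fixed sets, and let $T^*=f(T_1)\cap f(T_2)$. Then
\[
H(b_{T^*}|V')\le H(b_{T^*}|a_{T_1},V')+H(b_{T^*}|a_{T_2},V')+I(a_{T_1};a_{T_2}|V').
\]
The first two terms are $O(\eta d\omega)$ by the choice of $f$. The third is $O(\eta d\omega)$ by Lemma~\ref{l:count}(i). So $T^*\approx\emptyset$. Thus $a_{T_1\cup T_2}$ determines $b$ on each of the sets $f(T_1)\cup f(T_2)$ and $f(T_1\cup T_2)$, and both have mean size at least $|T_1\cup T_2|-O(\eta\omega)$. Lemma~\ref{l:count}(iii), used in both directions, gives
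\[
f(T_1\cup T_2)\approx f(T_1)\cup f(T_2)\approx f(T_1)\sd f(T_2).
\]
For arbitrary fixed $T_1,T_2$, apply this to each two of the disjoint sets $T_1\setminus T_2$, $T_2\setminus T_1$ and $T_1\cap T_2$. We get
\begin{equation}\label{e:add}
f(T_1\sd T_2)\approx f(T_1)\sd f(T_2).
\end{equation}

\emph{The map $f$ is close to a linear map.} Fix a value of $(A,B,V)$ and a site $v$. Put $\psi(T)=-1$ if $v\in f(T)$, and $\psi(T)=1$ otherwise. Let $\epsilon_v$ be the probability that $\psi(T_1)\psi(T_2)\ne\psi(T_1\sd T_2)$ for independent uniform $T_1,T_2$. The Fourier coefficients $\hat\psi(I)=\E_T\,\psi(T)(-1)^{|T\cap I|}$ satisfy, as in \cite{BCHKS96},
\[
1-2\epsilon_v=\sum_I\hat\psi(I)^3\le\max_I\hat\psi(I).
\]
Let $I_v$ be a maximizer. Then $\psi(T)=(-1)^{|T\cap I_v|}$ for all but a fraction $\epsilon_v$ of the sets $T$. Define
\[
\Phi(T)=\{v:|T\cap I_v|\text{ is odd}\}.
\]
By \eqref{e:add}, $\E\sum_v\epsilon_v=O(\eta\omega)$. So $f(T_0)\approx\Phi(T_0)$ for a fresh set $T_0$. For any fixed $T$, it follows that
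\[
f(T)\approx f(T_0)\sd f(T_0\sd T)\approx\Phi(T_0)\sd\Phi(T_0\sd T)=\Phi(T).
\]
Consequently, for every fixed $T$,
\begin{equation}\label{e:Phi}
a_T\dt b_{\Phi(T)},\qquad\E|\Phi(T)|=|T|\pm O(\eta\omega).
\end{equation}

\emph{The map $\Phi$ is close to a permutation.} Taking $T=\Omega$ in \eqref{e:Phi} shows that, on average, $O(\eta\omega)$ of the sets $I_v$ are empty. Next let $T$ contain each site independently with probability $1/4$. Given $I_v$, the probability that $v\in\Phi(T)$ is $(1-2^{-|I_v|})/2$. This is $1/4$ if $|I_v|=1$, and at least $3/8$ if $|I_v|\ge2$. So \eqref{e:Phi} shows that, on average, $O(\eta\omega)$ of the sets $I_v$ have two or more elements.

Let $J$ be the set of sites $u$ such that no $I_v$ equals $\{u\}$. Every $v\in\Phi(J)$ has $|I_v|\ge2$, and so $\Phi(T_0)\approx\Phi(T_0\sd J)$. Both $T_0$ and $T_0\sd J$ are fresh. By \eqref{e:Phi} and Lemma~\ref{l:count}(iii),
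\[
a_{T_0}\dt b_{\Phi(T_0)}\dt b_{\Phi(T_0\sd J)}\dt a_{T_0\sd J}.
\]
Lemma~\ref{l:count}(iv) now gives $\E|J|=2\,\E|J\setminus T_0|=O(\eta\omega)$.

For each $u\notin J$, let $\tau_gu$ be a site $v$ with $I_v=\{u\}$. This map is injective, and we extend it to a permutation of $\Omega$. Then $|\tau_gT\sd\Phi(T)|\le|J|$ for every $T$. The lemma follows from \eqref{e:Phi}.
\end{proof}

The permutations $\tau_g$ define a random action $\tau$ on $\Omega$. We finish by showing that, for most sites $u$, the words of $\cW$ fixing $u$ are exactly those in $\Fix(\ell_u)$.

\emph{Step 1: the streams $\alpha^w$ follow $\tau$.} Fix a link $(w,g)$ and a set $T$. Let $T'$ be given by Lemma~\ref{l:check} for the type 1 check from $\alpha^{wg}$ to $\alpha^w$. Let $T''$ be given by that lemma for the type 2 check of the link. Together with Lemma~\ref{l:perm}, this yields
\[
(\alpha^{wg}_T,\beta^g_T)\dt\big(\alpha^w_{T'\cup T''},\ \beta^e_{\tau_gT\cup T''}\big).
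\]
By Lemma~\ref{l:count}(i),
\[
\E|T'\cup T''|+\E|\tau_gT\cup T''|\le2|T|+O(\eta\omega).
\]
Each of $T'$, $T''$ and $\tau_gT$ has mean size at least $|T|-O(\eta\omega)$. Hence $T'\approx T''\approx\tau_gT$. With Lemma~\ref{l:count}(iii), we obtain
\begin{equation}\label{e:link}
\alpha^{wg}_T\dt\alpha^w_{\tau_gT}\qquad\text{and}\qquad\alpha^w_{\tau_gT}\dt\alpha^{wg}_T .
\end{equation}

We claim that $\alpha^e_{\tau_wT}\dt\alpha^w_T$ for all $w\in\cW$ and all fresh $T$. This is trivial for $w=e$. Otherwise write $w=w'g^{\pm1}$ with $w'$ shorter than $w$, and put $T_1=\tau_g^{\pm1}T$, which is fresh. Then
\[
\alpha^e_{\tau_wT}=\alpha^e_{\tau_{w'}T_1}\dt\alpha^{w'}_{T_1}\dt\alpha^w_T .
\]
The first arrow holds by induction on the length. The second is \eqref{e:link}, for the link $(w',g)$ if the exponent is $1$ and for the link $(w,g)$ if it is $-1$.

\emph{Step 2: words in $\Fix(\ell_u)$ fix $u$.} Let $\Omega_w=\{u:w\in\Fix(\ell_u)\}$, and let $T$ be fresh. By Step 1 and \eqref{e:tie}, $\alpha^e_{\tau_wT}\dt\alpha^e_{T\cap\Omega_w}$. Lemma~\ref{l:count}(iv) gives
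\[
\E\big|(T\cap\Omega_w)\setminus\tau_wT\big|=O(\eta\omega).
\]
Given $\tau$, a site $u$ with $\tau_wu\ne u$ lies in $T\setminus\tau_wT$ with probability $1/4$. So the expected number of sites of $\Omega_w$ moved by $\tau_w$ is $O(\eta\omega)$.

\emph{Step 3: other words do not fix $u$.} Consider the type 3 check of a link $(w,g)$ and a color $\chi$. Lemma~\ref{l:check} with $T=E$ gives a set $T'\subseteq E'$ with $\beta^g_E\dt\beta^e_{T'}$ and $\E|T'|\ge|E|-O(\eta\omega)$. By Lemmas~\ref{l:perm} and~\ref{l:count}(iii), $\E|\tau_gE\setminus E'|=O(\eta\omega)$. Summing over links and colors, we find that
\[
\ell_u(wg)=\ell_{\tau_gu}(w)\qquad\text{for every link }(w,g),
\]
except at $O(\eta\omega)$ sites $u$ on average. Now remove the letters of a word one at a time, as in Step 1. Each $\tau_g$ is a permutation, so each removal adds $O(\eta\omega)$ exceptional sites on average. We get
\[
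\ell_u(w)=\ell_{\tau_wu}(e)\qquad\text{for every }w\in\cW,
\]
except at $O(\eta\omega)$ sites on average. At any other site, $\tau_wu=u$ implies $w\in\Fix(\ell_u)$.

By Steps 2 and 3, $\{w\in\cW:\tau_wu=u\}=\Fix(\ell_u)\in\cA$ for all but $O(\eta\omega)$ sites on average. Some realization of $\tau$ therefore has at most $c_\cT\eta\omega$ rejected points. \qed

\subsection{Proofs of Theorem~\ref{t:main} and Corollaries~\ref{c:formula}--\ref{c:channel}}

\emph{Theorem~\ref{t:main}.} Compute $\cT$ and $\gamma$ from Theorem~\ref{t:bclv}, and choose $\eta$ with $c_\cT\eta<\gamma$. The balanced distributions form a rational polytope. Compute its vertices $\nu_1,\dots,\nu_J$. Let $\mathcal N$ be the finite set of distributions
\[
\frac{\sum_ia_i\nu_i}{\sum_ia_i},\qquad a_i\in\{0,1,\dots,J/\eta\}\ \text{ not all zero}.
\]
If the polytope is empty, so is $\mathcal N$. Output $(P_\nu,\theta_\nu)$ for all $\nu\in\mathcal N$.

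Suppose that $M$ halts. Write the distribution $\mu$ of Theorem~\ref{t:complete} as a convex combination $\sum_it_i\nu_i$, and take $a_i=\lceil t_iJ/\eta\rceil$. The resulting $\nu\in\mathcal N$ satisfies $\nu\ge\mu/(1+\eta)\ge(1-\eta)\mu$. So $C_2(P_\nu)\ge\theta_\nu+G$.

Conversely, suppose that $C(P_\nu)>\theta_\nu$ for some $\nu\in\mathcal N$. Then the hypothesis of Theorem~\ref{t:sound} holds for small $\epsilon,\delta$ and large $n$. Some action has less than a fraction $\gamma$ of its points rejected, so $M$ halts. \qed

\emph{Corollary~\ref{c:formula}.} We may assume that $b$ is an integer. Apply Theorem~\ref{t:main} with $G=2b+1$. Then $M$ fails to halt exactly when $\Psi(P_i)<\theta_i+b+1$ for every $i$. If $\Psi$ were computable from above, the non-halting machines could be enumerated, which is impossible. The output of an approximation algorithm would be such a function $\Psi$. \qed

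\emph{Corollary~\ref{c:block}.} Suppose that such an algorithm exists. Given $M$, build the sources above with $G=2$. For each $\nu\in\mathcal N$, run the algorithm on $P_\nu$ with $\epsilon=1/(2\theta_\nu+2)$, and let $n_\nu$ be its output. If $M$ halts, then for some $\nu$ there is an $(\epsilon,\epsilon)$-SK of length $k\ge n_\nu(\theta_\nu+1)$ at blocklength $n_\nu$. Then $(1-2\epsilon)k\ge n_\nu\theta_\nu$. By Theorem~\ref{t:sound}, some action on $n_\nu|\Omega_0|$ points has less than a fraction $\gamma$ of its points rejected. If $M$ does not halt, there is no such action of any size. An exhaustive search over the actions of these finitely many sizes would decide whether $M$ halts. \qed

\emph{Corollary~\ref{c:channel}.} Given a source $P$, identify the alphabet of $X$ with an abelian group. Define a channel that, on input $X'$, draws an independent sample $(X,Y,Z)$ from $P$. It gives $(Y,X'+X)$ to party 2 and $(Z,X'+X)$ to the eavesdropper.

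In the source model, party 1 can simulate the $t$th channel use by announcing $X'_t+X_t$ and otherwise ignoring $X_t$. In the channel model, party 1 can send independent uniform inputs, and party 2 can announce the sums $X'_t+X_t$. These sums are independent of $(X^n,Y^n,Z^n)$, and they let party 1 recover $X^n$. Each model thus simulates the other, and the SK capacity of the channel is $C(P)$. Now apply Corollary~\ref{c:formula}. \qed

\end{document}
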